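\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newcommand\E{\mathop{\mathbb{E}}\nolimits}
\newcommand\F{\mathbb{F}_p}
\newcommand\eps{\varepsilon}
\newcommand\norm[1]{\|#1\|}
\newcommand\Inf{{\sf Inf}}
\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}

\title{A Subexponential Counting Lemma for Somewhat Restricted $3$-APs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a prime $p\geq 3$. Bhangale, Khot, Liu and Minzer showed that a set of density $\alpha$ in $\F^n$ contains a fraction $\beta(\alpha)>0$ of the progressions $(x,x+d,x+2d)$ with $d\in\{0,1,2\}^n$. Their argument gives a tower-type bound at best. We prove that one may take
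\[
\beta=\exp\big(-\exp(C\sqrt{k\log k})\big),\qquad k=\log(3/\alpha),
\]
so that $\beta\geq\exp(-\alpha^{-o(1)})$. We also prove that a set with no non-trivial progression of this kind has density at most $3\exp(-c\log^2n/\log\log n)$, which decays faster than any power of $n$.

The main ingredient is that the count depends analytically on the law of a coordinate of $d$, uniformly in $n$, even when the support of this law grows. This lets us make a few coordinates of $d$ unrestricted, use the Kelley--Meka theorem there, and extrapolate back.
\end{abstract}

\section{Introduction}

By Roth's theorem~\cite{Roth}, every dense set of integers contains a three-term arithmetic progression. Meshulam~\cite{Mes} proved the analog in $\F^n$, and there the quantitative picture is now well understood. Progression-free sets are exponentially small~\cite{EG}, and a set of density $\alpha$ contains an $\alpha^{O_p(1)}$ fraction of all progressions~\cite{FL}. Far less is known when the common difference must lie in a small product set.

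\subsection{Restricted Differences in the Finite Field Setting}

Following~\cite{BKLM}, we call $(x,x+d,x+2d)$ a \emph{somewhat restricted $3$-AP} if $x\in\F^n$ and $d\in\{0,1,2\}^n\setminus\{0\}$. There are two basic questions about these patterns; see also~\cite{HHM}.
\begin{enumerate}
\item {\bf Existence:} Bhangale, Khot and Minzer~\cite{BKM} proved that a set avoiding them has density $O((\log\log\log n)^{-c})$. A bound of the same shape holds for differences in $\{0,1\}^n$~\cite{Lines}. Conlon, Fox and Pham~\cite{CFP} obtained an exponential bound for differences in $S^n$ with $0\in S$ and $|S|>(p+1)/2$. For $S=\{0,1,2\}$ this covers only $p=3$.
\item {\bf Counting:} Bhangale, Khot, Liu and Minzer~\cite{BKLM} proved that a set of density $\alpha$ contains a fraction $\beta(\alpha,p)>0$ of the patterns. They use an arithmetic regularity lemma, so $1/\beta$ is at best of tower type. Costa~\cite{Costa} has since proved a counting lemma for every distribution on triples with equal marginals and positive diagonal, including differences in $\{0,1\}^n$; see his paper for related results of Manuja and of Shahab. His proof uses compactness and the triangle removal lemma, and his theorem states no bound.
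\end{enumerate}

\subsection{Main Results}

Throughout, $p\geq3$ is a fixed prime, and $c,C>0$ denote constants that depend only on $p$ and may change from line to line.

\begin{thm}\label{thm:main}
Let $0<\alpha\leq1$ and $k=\log(3/\alpha)$. For every $n$ and every $A\subseteq\F^n$ of density at least $\alpha$,
\[
\Pr_{x\in\F^n,\ d\in\{0,1,2\}^n}[x,x+d,x+2d\in A]\geq\exp\big(-\exp(C\sqrt{k\log k})\big).
\]
\end{thm}

We deduce Theorem~\ref{thm:main} from the following existence result.

\begin{thm}\label{thm:exist}
Let $0<\alpha\leq 1$, $k=\log(3/\alpha)$ and $n\geq\exp(C\sqrt{k\log k})$. Then every $A\subseteq\F^n$ of density at least $\alpha$ contains $x,x+d,x+2d$ for some $d\in\{0,1,2\}^n$ in which each of $0,1,2$ appears. In particular, for $n\geq3$, a subset of $\F^n$ with no somewhat restricted $3$-AP has density at most
\[
3\exp\Big(-c\,\frac{\log^2n}{\log\log n}\Big).
\]
\end{thm}

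One would like to have $\beta=\alpha^{O_p(1)}$, as for unrestricted progressions. We do not prove this, and we do not treat differences in $\{0,1\}^n$; see Section~\ref{sec:discussion}.

\subsection{Techniques}

Let $\Psi(s)$ be the normalized count of progressions in $A$ when each coordinate of $d$ is uniform in $\F$ with probability $s$, and uniform in $\{0,1,2\}$ otherwise. We want a lower bound on $\Psi(0)$.

\paragraph{Extrapolation.} In Section~\ref{sec:tame} we show that $\Psi$ is extremely close, on $[0,1/2]$, to a polynomial of degree $O(k)$. By the Markov brothers' inequality it is then enough to understand $\Psi(s)$ for $s\geq k^{-3}$. Analytic dependence on the underlying distribution is also central in Costa's proof~\cite{Costa}, which builds on work of Belhia and of Braverman and Minzer. There the perturbations stay inside the support, whereas we must leave it. Our proof uses a polynomial form, for this one pattern, of the inverse theorem of~\cite{BKM4}. We combine it with the device of passing to dual functions, familiar from the work of Peluse and Prendiville~\cite{PP}.

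\paragraph{Taking only large density increments.} For $s\geq k^{-3}$ there is a set $H$ of about $k^{-3}n$ coordinates on which the progression is unrestricted. A density increment on a subspace of $\F^H$ costs a factor $k^{O(1)}$ in the dimension. We therefore take one only if it multiplies the density by $e^M$, for a large parameter $M$. When none is left, the Kelley--Meka theorem~\cite{KM} shows that $A$ behaves like a set of density $e^{-M}$ (Section~\ref{sec:sparse}). After a regularization that costs only $e^{O(M)}$ coordinates, $\Psi$ agrees for $s\geq k^{-3}$ with a count in Gaussian space. As in~\cite{BKLM}, we bound the Gaussian count using~\cite{CDP}. This bound remains valid at $s=0$. In total we need dimension $k^{O(k/M)}e^{O(M)}$, and we choose $M=\sqrt{k\log k}$.

\paragraph{From existence to counting.} Averaging Theorem~\ref{thm:exist} over random identifications of coordinates gives many progressions, but with the wrong frequencies of $0,1,2$ in $d$. We correct the frequencies by analytic continuation. A Gaussian comparison shows that the count cannot nearly vanish exactly at the uniform frequencies.

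\section{Preliminaries}

\paragraph{Notations.} Let $\omega=e^{2\pi{\bf i}/p}$, $\chi_\xi(x)=\omega^{\xi\cdot x}$ and $\widehat f(\xi)=\E f\overline{\chi_\xi}$. The Hamming weight of $\xi$ is $|\xi|$. A function has degree at most $D$ if $\widehat f(\xi)=0$ for $|\xi|>D$, and $f^{\leq D}$ is the projection of $f$ onto such functions. The noise operator $\mathrm T_\rho$ multiplies $\widehat f(\xi)$ by $\rho^{|\xi|}$. We write $L_if=f-\E_{x_i}f$ and $\Inf_i[f]=\norm{L_if}_2^2$. By $H\subseteq_\sigma J$ we mean that each element of $J$ is put in $H$ independently with probability $\sigma$. We identify $\F^H$ with the vectors supported on $H$.

Let $\mu$ and $u$ be the uniform distributions on $\{0,1,2\}$ and on $\F$. For a measure $\nu$ on $\F^n$, let
\[
\Lambda_\nu(f,g,h)=\sum_d\nu(d)\E_xf(x)g(x+d)h(x+2d),\qquad \Lambda_\nu(f)=\Lambda_\nu(f,f,f).
\]
For a distribution $w$ on $\F$ we abbreviate $\Lambda_{w^{\otimes n}}$ to $\Lambda_w$.

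\begin{definition}
A distribution $w$ on $\F$ is \emph{admissible} if $w\geq\mu/4$ pointwise. A product distribution is admissible if all its factors are.
\end{definition}

\begin{fact}\label{fact:hyp}
For all $\kappa>0$ there are $\rho,\theta\in(0,1)$ such that the following holds. Let $a\in\F^n$ have independent coordinates, each of which has two values of probability at least $\kappa$. Then $|\E\chi_\xi(a)|\leq\rho^{|\xi|}$ for all $\xi$, and $\E_{x,a}f(x)f(x+a)\leq(\E f)^{1+\theta}$ for all $f\colon\F^n\to[0,1]$.
\end{fact}
\begin{proof}
The first claim is clear. It bounds the expectation in the second by $\norm{\mathrm T_{\sqrt\rho}f}_2^2$, which is at most $\norm f_{2/(1+\theta)}^2$ by hypercontractivity~\cite[Chapter 10]{OD}.
\end{proof}

\subsection{Tame Functions}

Fix $c_0=c_0(p)>0$ small enough for Theorem~\ref{thm:tame} and Lemma~\ref{lem:gtame} below.

\begin{definition}
A function $\psi$ on a compact interval is \emph{$B$-tame} if $|\psi|\leq B$ and, for every integer $D\geq0$, it is uniformly within $Be^{-c_0D}$ of a polynomial of degree at most $D$.
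\end{definition}

Tameness is preserved by averaging, by restriction to a subinterval and by affine changes of variable. We use Bernstein's classical theorem in both directions. A function that is holomorphic and bounded by $1$ on a fixed neighborhood of $[0,1]$ has $j$th Chebyshev coefficient at most $2e^{-cj}$. Conversely, a $B$-tame function on $[0,1]$ extends holomorphically to a fixed neighborhood, on which it is bounded by $CB$.

\begin{fact}\label{fact:tame}
Let $\psi$ be $B$-tame on $[0,1]$, let $0<\eps\leq B$, and set $L=1+\log(B/\eps)$.
\begin{enumerate}
\item If $|\psi|\leq\eps$ on $[\eta,1]$ and $\eta\leq c/L^2$, then $|\psi|\leq5\eps$ on $[0,1]$.
\item If $\max|\psi|\geq\eps$, then every subinterval of length $\ell$ has a point at which $|\psi|\geq B(\ell/2)^{CL}$.
\end{enumerate}
\end{fact}
\begin{proof}
For the first item, take a polynomial $Q$ of degree $D\leq CL$ within $\eps$ of $\psi$. The Markov brothers' inequality $\norm{Q'}_\infty\leq2D^2\norm Q_\infty$ gives $\norm Q_\infty\leq2\eps+2D^2\eta\norm Q_\infty$, so $\norm Q_\infty\leq4\eps$.

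For the second item, Jensen's formula shows that $\psi$ has $N\leq CL$ zeros $z_j$ in a fixed smaller neighborhood of $[0,1]$. Divide them out and apply Harnack's inequality to the logarithm of the modulus. This gives $|\psi(s)|\geq Be^{-CL}\prod_j|s-z_j|$ on $[0,1]$. Finally, a monic polynomial of degree $N$ reaches $(\ell/4)^N$ in absolute value on every interval of length $\ell$.
\end{proof}

\subsection{Gaussian Space and the Invariance Principle}

Let the entries of $\mathbf e\colon\F\to\mathbb R^{p-1}$ be an orthonormal basis of the real mean-zero functions on $\F$. A function on $\F^n$ is a multilinear polynomial in the vectors $\mathbf e(x_i)$, so it can also be evaluated on Gaussian vectors. Let $\Sigma_w$ be the covariance matrix of $(\mathbf e(x),\mathbf e(x+d),\mathbf e(x+2d))$ for $x\sim u$ and $d\sim w$. It is linear in $w$, its three diagonal blocks are the identity, and $\Sigma_u=I$.

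The matrix $\Sigma_\mu$ is positive definite. Indeed, suppose that $f_0(x)+f_1(x+d)+f_2(x+2d)=0$ for all $x\in\F$ and $d\in\{0,1,2\}$. Then $\sum_l\widehat{f_l}(t)\omega^{ltd}=0$ for $d=0,1,2$. For $t\neq0$ this is a non-singular Vandermonde system, so each $f_l$ is constant. Hence $\Sigma_w\succeq\Sigma_\mu/4\succeq cI$ for all admissible $w$.

For a covariance matrix $\Sigma$ with identity diagonal blocks, let
\[
\Gamma_\Sigma(F_0,F_1,F_2)=\E F_0(X_0)F_1(X_1)F_2(X_2),\qquad\Gamma_\Sigma(F)=\Gamma_\Sigma(F,F,F),
\]
where $(X_0,X_1,X_2)$ consists of $n$ independent copies of $N(0,\Sigma)$.

\begin{thm}[\cite{CDP}; see also {\cite[Theorem A.1]{BKLM}}]\label{thm:cdp}
If $\Sigma\succeq\lambda I$ with $\lambda>0$, and $F_0,F_1,F_2$ take values in $[0,1]$, then $\Gamma_\Sigma(F_0,F_1,F_2)\geq(\E F_0\cdot\E F_1\cdot\E F_2)^{1/\lambda}$.
\end{thm}

\begin{thm}[Invariance principle~\cite{MOO,Mos}]\label{thm:inv}
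Let $x$ be uniform, let $d\sim\bigotimes_i w_i$, and let $O\subseteq[n]$. Let $P_1,\ldots,P_m$ be real functions of degree at most $D$, where $D\geq1$, each evaluated at one of $x,x+d,x+2d$. Assume that $\norm{P_j}_2\leq1$, and that $\Inf_i[P_j]\leq\tau$ for $i\notin O$. Let $\psi\colon\mathbb R^m\to\mathbb R$, which may depend on $(x_O,d_O)$, have third partial derivatives bounded by $B$. Then replacing each coordinate $i\notin O$ by an independent $N(0,\Sigma_{w_i})$ vector changes $\E\psi(P_1,\ldots,P_m)$ by at most $Bm^3C^D\sqrt\tau$.
\end{thm}

The set $O$ does not affect the usual proof. By Taylor's formula and hypercontractivity, replacing coordinate $i$ costs at most $Bm^2C^D\sum_j\Inf_i[P_j]^{3/2}$, and $\sum_i\Inf_i[P_j]\leq D$.

\subsection{The Kelley--Meka Theorem}

For a real function $g$ on a finite $\F$-vector space $U$, let $(g\star g)(y)=\E_xg(x)g(x+y)$.

\begin{thm}[{\cite[Section 2]{KM}}]\label{thm:km}
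Let $B\geq e$, $q\geq2$ and $0<\eps\leq c$. Suppose that $g\colon U\to[0,B]$ has mean $1$, and has average at most $1+\eps$ on every affine subspace of codimension at most $(q\log B/\eps)^C$. Then $\norm{g\star g-1}_q\leq C\eps$.
\end{thm}

In~\cite{KM} this is proved for normalized indicators of sets. To pass to functions, take a random subset of $U\times\F^N$ containing each $(x,y)$ independently with probability $g(x)/B$. For large $N$, Chernoff's bound and a union bound show that it satisfies the hypothesis with $2\eps$ in place of $\eps$. Then average over $y$, use Jensen's inequality and let $N\to\infty$.

\section{Varying the Law of the Common Difference}\label{sec:tame}

\subsection{An Inverse Theorem with Polynomial Bounds}

Define $\norm f_*^2=\max_\xi\sum_\beta2^{-|\beta|}|\widehat f(\xi+\beta)|^2$. If $f$ is $1$-bounded, then for every $D$,
\begin{equation}\label{eq:ball}
\norm f_*^2\leq2^{-D}+\max_\xi\sum_{|\beta|\leq D}|\widehat f(\xi+\beta)|^2.
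\end{equation}

\begin{lemma}\label{lem:inverse}
There is $\theta=\theta(p)\in(0,1)$ such that $|\Lambda_\nu(f_0,f_1,f_2)|\leq\min_j\norm{f_j}_*^\theta$ for all admissible product distributions $\nu$ and all $1$-bounded $f_0,f_1,f_2$.
\end{lemma}
\begin{proof}
Let $f$ be any of the three functions, and call the others $g,h$. A change of variables gives $\Lambda_\nu=\E g(v)f(v+\kappa d)h(v+\kappa'd)$, where $\kappa,\kappa',\kappa-\kappa'$ are non-zero in $\F$. Apply Cauchy--Schwarz in $v$, let $d'$ be the second copy of $d$, and put $a=d'-d$ and $F_a(y)=f(y)\overline{f(y+\kappa a)}$. We get
\[
|\Lambda_\nu|^2\leq\E_{a,y}\Big[h(y)\overline{h(y+\kappa'a)}\;\E\big[F_a(y+(\kappa-\kappa')d)\,\big|\,a,y\big]\Big].
\]
By Cauchy--Schwarz and Parseval,
\[
|\Lambda_\nu|^4\leq\E_a\sum_\xi|\widehat{F_a}(\xi)|^2\prod_i\big|\E[\omega^{(\kappa-\kappa')\xi_id_i}\mid a_i]\big|^2.
\]
Given $a_i=0$, or given $a_i=1$, each of the events $d_i=0$ and $d_i=1$ has probability at least $1/144$. In that case the $i$th factor is at most $1-\sigma$ whenever $\xi_i\neq0$, for a constant $\sigma\in(0,1/2]$. Let $J\subseteq_\sigma\{i:a_i\in\{0,1\}\}$. The product is at most $\Pr[\xi_J=0\mid a]$, and so
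\[
|\Lambda_\nu|^4\leq\E_{J,a}\E_{t\in\F^{\bar J}}\big|\E_{y\in\F^J}F_a(t,y)\big|^2.
\]

Given $J$, the coordinates of $a$ are independent, and each takes both values $0$ and $1$ with probability at least $c$. So Fact~\ref{fact:hyp} applies. Write $f_t=f(t,\cdot)$ and $t'=t+\kappa a_{\bar J}$. The inner average equals $\sum_\zeta\widehat{f_t}(\zeta)\overline{\widehat{f_{t'}}(\zeta)\chi_\zeta(\kappa a_J)}$. Its mean square over $a_J$ is at most
\[
\sum_{\zeta,\zeta'}\big|\widehat{f_t}(\zeta)\widehat{f_{t'}}(\zeta')\big|\,\big|\widehat{f_t}(\zeta')\widehat{f_{t'}}(\zeta)\big|\rho^{|\zeta-\zeta'|}
\leq\sum_{\zeta,\zeta'}|\widehat{f_t}(\zeta)|^2|\widehat{f_{t'}}(\zeta')|^2\rho^{|\zeta-\zeta'|}
=\E_{I\subseteq_{1-\rho}J}\sum_{b\in\F^I}m_b(t)m_b(t'),
\]
where $m_b(t)=\sum_{\zeta_I=b}|\widehat{f_t}(\zeta)|^2\in[0,1]$. Note that $\E_tm_b=\sum_{\xi_I=b}|\widehat f(\xi)|^2$. Averaging over $(t,t')$ with Fact~\ref{fact:hyp}, we get
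\[
|\Lambda_\nu|^4\leq\E_I\sum_\xi|\widehat f(\xi)|^2\Big(\sum_{\beta_I=0}|\widehat f(\xi+\beta)|^2\Big)^\theta\leq\max_\xi\Big(\sum_\beta(1-c)^{|\beta|}|\widehat f(\xi+\beta)|^2\Big)^\theta.
\]
The last step uses Jensen's inequality and the fact that $I$ contains each coordinate independently with probability at least $c$. By H\"older's inequality the last sum is at most $\norm f_*^{c'}$ for a constant $c'>0$. Decreasing $\theta$ completes the proof.
\end{proof}

\subsection{The Count Is Tame}

\begin{thm}\label{thm:tame}
Let $w_i^0,w_i^1$ be admissible for $i\in[n]$, and let $\nu_s=\bigotimes_i((1-s)w_i^0+sw_i^1)$. For all $1$-bounded $f,g,h$, the function $s\mapsto\Lambda_{\nu_s}(f,g,h)$ is $C$-tame on $[0,1]$.
\end{thm}
\begin{proof}
Let $\mathrm T=\mathrm T_{1/2}$. Call a function \emph{special} if it equals $\chi_\xi\cdot\mathrm Tv$ for some $\xi$ and some $1$-bounded $v$. Special functions are $1$-bounded.

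\paragraph{Special functions.} Let $f_l=\chi_{\xi^l}\mathrm Tv_l$ for $l=0,1,2$. We claim that the polynomial $\Lambda_{\nu_s}(f_0,f_1,f_2)$ is bounded by $1$ at every $s=s_0+z$ with $s_0\in[0,1]$, $z\in\mathbb C$ and $|z|\leq c$. It is the integral of $v_0\otimes v_1\otimes v_2$ against $\bigotimes_i\kappa_i^s$, where
\[
\kappa_i^s(y_0,y_1,y_2)=\sum_{d\in\F}\big((1-s)w_i^0+sw_i^1\big)(d)\ \E_{x\in\F}\prod_{l=0}^2\omega^{\xi_i^l(x+ld)}\,\mathrm T(x+ld,y_l).
\]
All the transition probabilities $\mathrm T(\cdot,\cdot)$ are at least $1/(2p)$.

Suppose that the phase $\prod_l\omega^{\xi_i^l(x+ld)}$ is not identically $1$. Then it is non-constant on $\F\times\{0,1\}$, and cancellation gives $\norm{\kappa_i^{s_0}}_1\leq1-c$. Hence $\norm{\kappa_i^s}_1\leq1$ for small $|z|$.

Otherwise, for every $s_0\in[0,1]$, $\kappa_i^{s_0}$ is a probability distribution with uniform marginals, and $\kappa_i^{s_0}\geq u^{\otimes3}/8$. So $\kappa_i^s$ is a convex combination of a probability distribution and of
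\[
\lambda_i=u^{\otimes3}+8z(\kappa_i^1-\kappa_i^0).
\]

Expand these convex combinations and condition on all the coordinates that do not use $\lambda_i$. It remains to bound by $1$ the integral of three $1$-bounded functions against a product of $\lambda_i$'s. The coefficient $\widehat\lambda_i(t_0,t_1,t_2)=\int\chi_{t_0}\otimes\chi_{t_1}\otimes\chi_{t_2}\,d\lambda_i$ equals $1$ at the origin, vanishes if exactly one $t_l$ is non-zero, and is at most $16|z|$ in absolute value otherwise. For non-negative unit vectors $a_0,a_1,a_2\in\mathbb R^{\F}$, put $b_l=1-a_l(0)^2$. Then for small $|z|$,
\[
\sum_{t_0,t_1,t_2}|\widehat\lambda_i(t_0,t_1,t_2)|\prod_la_l(t_l)\leq\prod_l\sqrt{1-b_l}+C|z|\sum_lb_l\leq1.
\]
Apply this one coordinate at a time to the absolute values of the Fourier coefficients. It bounds the integral by the product of the three $2$-norms, which proves the claim.

\paragraph{General functions.} Fix $j$, and let $\Lambda'(f,g,h)$ be half the $j$th Chebyshev coefficient of $s\mapsto\Lambda_{\nu_s}(f,g,h)$. It is the integral of $\Lambda_{\nu_s}$ against a signed measure on $[0,1]$ of total variation at most $1$. So Lemma~\ref{lem:inverse} holds for $\Lambda'$. By the claim, $|\Lambda'|\leq e^{-cj}$ on special functions.

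Let $\eps=|\Lambda'(f,g,h)|$, and write $\Lambda'(\cdot,g,h)=\langle\cdot,F\rangle$. Then $F$ is $1$-bounded, and
\[
\eps^2\leq\norm F_2^2=\Lambda'(F,g,h)\leq\norm F_*^\theta.
\]
For a suitable $\xi$ we have $\norm F_*^2=\langle f',F\rangle=\Lambda'(f',g,h)$, where $f'=\chi_\xi\mathrm T(\overline{\chi_\xi}F)$. So we may replace $f$ by a special function at the cost of replacing $\eps$ by $\eps^{4/\theta}$. Doing the same for $g$ and then for $h$ gives $\eps^{(4/\theta)^3}\leq e^{-cj}$. Thus the Chebyshev coefficients decay geometrically, at a rate that depends only on $p$.
\end{proof}

\section{Gaussian Models}

\subsection{The Gaussian Count Is Tame}

Let $\Sigma(t)=I+t(\Sigma_\mu-I)$, so that $\Sigma_{(1-s)\mu+su}=\Sigma(1-s)$. Fix constants $t_1>1$ and $\sigma_0>0$ such that $\Sigma(t)\succeq2\sigma_0^2I$ for $t\in[0,t_1]$. The values $t>1$ correspond to negative $s$, and we will need them.

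\begin{lemma}\label{lem:gtame}
If $F$ takes values in $[0,1]$, then $t\mapsto\Gamma_{\Sigma(t)}(F)$ is $C$-tame on $[0,t_1]$.
\end{lemma}
\begin{proof}
Let $G(y)=\E F(y+\sigma_0Z)$ for a standard Gaussian $Z$. Then $\Gamma_{\Sigma(t)}(F)=\E G(Y_0)G(Y_1)G(Y_2)$, where each of the $n$ coordinates of $Y$ has covariance $\Sigma(t)-\sigma_0^2I$. Bessel's inequality for Hermite polynomials gives the pointwise Hilbert--Schmidt bound $\norm{\nabla^mG}_{\rm HS}\leq\sqrt{m!}\,\sigma_0^{-m}$.

Differentiating in $t$ applies the operator $\sum_{l<l'}\langle\nabla_l,M_{ll'}\nabla_{l'}\rangle$ inside the expectation. Here $M_{ll'}$ acts on each coordinate as an off-diagonal block of $\Sigma_\mu$, so it has norm at most $1$. A contraction of three tensors along a triangle is at most the product of their Hilbert--Schmidt norms. Hence the $j$th derivative has absolute value at most
\[
\sum_{a+b+e=j}\frac{j!}{a!\,b!\,e!}\sqrt{(a+b)!\,(a+e)!\,(b+e)!}\ \sigma_0^{-2j}\leq j!\,C^j,
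\]
where we used $(a+b)!\leq2^{a+b}a!\,b!$. So the function has a bounded holomorphic extension to a fixed neighborhood of $[0,t_1]$.
\end{proof}

\subsection{Regular Functions}

We build bounded models from the logistic function $\phi(y)=1/(1+e^{-y})$. For $f\colon\F^n\to[0,1]$ and real $\Phi$, let $\ell_f(\Phi)=\E[\log(1+e^\Phi)-f\Phi]$. This functional is convex and non-negative, $\ell_f(0)=\log2$, and its gradient is $\phi(\Phi)-f$.

\begin{definition}
A function $f$ is \emph{$(D,\tau)$-regular} if $\Inf_i[f^{\leq3D}]\leq\tau$ for all $i$, and $\sum_{|\beta|\leq D}|\widehat f(\xi+\beta)|^2\leq\tau$ whenever $|\xi|>2D$.
\end{definition}

\begin{lemma}\label{lem:model}
There is $C_1=C_1(p)$ such that the following holds. Let $f\colon\F^n\to[0,1]$ be $(D,\tau)$-regular, where $D\geq1$ and $\tau\leq e^{-C_1D}$. Then there is a $[0,1]$-valued function $F$ on Gaussian space such that for all admissible $w$,
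\[
|\E F-\E f|\leq Ce^{-cD},\qquad|\Lambda_w(f)-\Gamma_{\Sigma_w}(F)|\leq Ce^{-cD}.
\]
\end{lemma}
\begin{proof}
Let $\lambda=2^{-D}$. Let $\Phi$ minimize $\ell_f(\Phi)+\frac\lambda2\norm\Phi_2^2$ among real functions of degree at most $3D$, and put $Q=\phi(\Phi)$. Then $\norm\Phi_2^2\leq2/\lambda$ and $(f-Q)^{\leq3D}=\lambda\Phi$. In particular $\norm{(f-Q)^{\leq3D}}_2^2\leq2\lambda$.

As $\phi$ is increasing, $\langle L_i\Phi,Q\rangle\geq0$. Hence
\[
\lambda\norm{L_i\Phi}_2^2=\langle L_i\Phi,f-Q\rangle\leq\norm{L_i\Phi}_2\sqrt\tau.
\]
As $\phi$ is $1$-Lipschitz, we get $\Inf_i[Q]\leq\Inf_i[\Phi]\leq\tau/\lambda^2$.

If $|\xi|>2D$ and $|\beta|\leq D$, then $\xi+\beta$ is non-zero on at least half of the support of $\xi$. So $Q$ has Fourier mass at most $2\tau/\lambda^2$ on the ball of radius $D$ around $\xi$. If $|\xi|\leq2D$, this ball consists of frequencies of weight at most $3D$. Thus~\eqref{eq:ball} gives $\norm{f-Q}_*^2\leq C2^{-D}$.

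By Lemma~\ref{lem:inverse}, replacing $f$ by $Q$ changes $\Lambda_w$ by at most $Ce^{-cD}$, and the same is true of the mean. Let $F$ be $\phi(\Phi)$ evaluated on Gaussian inputs. Apply Theorem~\ref{thm:inv} to $\sqrt{\lambda/2}\,\Phi$, with $O=\emptyset$. Passing from $Q$ to $F$ costs at most $C^D\sqrt\tau$, which is at most $e^{-D}$ if $C_1$ is large.
\end{proof}

\subsection{General Functions}

The next lemma lets us change the law of $d$ outside a bounded set of coordinates. Its model is built by boosting, as in~\cite{TTV}. The separation of characters from low-degree functions follows~\cite{BKLM}.

\begin{lemma}\label{lem:junta}
For all $f\colon\F^n\to[0,1]$ and $0<\eps\leq1/2$, there is $O\subseteq[n]$ of size at most $\eps^{-C}$ such that for all admissible $w$,
\[
\Lambda_{w^O\times\mu^{\bar O}}(f)\geq\Lambda_w(f)^C-\eps.
\]
\end{lemma}
\begin{proof}
Let $\delta$ be a large constant power of $\eps$, and set $D=\lceil2\log_2(1/\delta)\rceil$ and $m=\lceil\delta^{-2}\rceil$. Start with $\Phi=0$. Suppose that $\langle f-\phi(\Phi),{\rm Re}(\chi_\xi P)\rangle\geq\delta$ for some $\xi$ and some $P$ of degree at most $D$ with $\norm P_2\leq1$. Then add $\delta\,{\rm Re}(\chi_\xi P)$ to $\Phi$. As $\phi'\leq1/4$, this lowers $\ell_f(\Phi)$ by at least $7\delta^2/8$. So the process stops within $m$ steps. Padding with zero terms, we obtain
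\[
Q=\phi\Big(\delta\sum_{j\leq m}{\rm Re}(\chi_{\xi_j}P_j)\Big),\qquad\norm{f-Q}_*^2\leq2\delta^2.
\]
By Lemma~\ref{lem:inverse}, $\Lambda_\nu(f)=\Lambda_\nu(Q)+O(\delta^\theta)$ for every admissible $\nu$.

Let $\tau$ be a large constant power of $\delta$, and set $\sigma=\delta^2/(m^2D)$ and $\Delta=Cm/\sigma$. Put in $O$ all the coordinates that have influence greater than $\tau$ on some $P_j$. Let $W$ be the span of the restrictions of the $\xi_j$ to $\bar O$. While $W$ has a non-zero vector of weight less than $\Delta$, add its support to $O$ and update $W$. Each such step lowers $\dim W$, so in the end $|O|\leq mD/\tau+m\Delta\leq\eps^{-C}$.

Fix $v\in\{w,\mu\}$ and let $\nu=w^O\times v^{\bar O}$. For $y\in\F^{\bar O}$, define
\[
Q(x;y)=\phi\Big(\delta\sum_j{\rm Re}\big(\chi_{\xi_j}(x_O,y)P_j(x)\big)\Big).
\]
Let $x$ be uniform and $d\sim\nu$. Obtain $(x',d')$ from $(x,d)$ by resampling each coordinate outside $O$ with probability $\sigma$. Then $\E|P_j(x+ld)-P_j(x'+ld')|^2\leq2\sigma D$, and therefore
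\[
\Lambda_\nu(Q)=\E\prod_{l=0}^2Q\big(x+ld;(x'+ld')_{\bar O}\big)+O(\delta).
\]
For non-zero $(\xi,\xi')\in W^2$ we have $|\E[\chi_\xi(x')\chi_{\xi'}(d')\mid x,d]|\leq(1-c\sigma)^\Delta\leq\delta p^{-2m}$. Also, $Q(x;y)$ depends on $y$ only modulo $W^\perp$. So, with a further error $O(\delta)$, we may replace $(x'_{\bar O},d'_{\bar O})$ by a uniform pair $(y,a)$ independent of $(x,d)$.

Now apply Theorem~\ref{thm:inv} to the real and imaginary parts of the $P_j$. The error is at most $m^3C^D\sqrt\tau\leq\delta$. We conclude that
\[
\Lambda_\nu(f)=\E_{x_O,d_O,y,a}\,\Gamma_{\Sigma_v}(F_0,F_1,F_2)+O(\delta^\theta),
\]
where the $[0,1]$-valued functions $F_l$ depend on $(x_O,d_O,y,a)$ but not on $v$. Let $Z$ be the product of their three Gaussian means. Then $\Gamma_{\Sigma_w}\leq\min_l\E F_l\leq Z^{1/3}$, while $\Gamma_{\Sigma_\mu}\geq Z^C$ by Theorem~\ref{thm:cdp}. The lemma follows from Jensen's inequality.
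\end{proof}

\section{A Fourier Formula for Sparse Sets}\label{sec:sparse}

In this section $U$ is a finite $\F$-vector space, and $\Lambda$ denotes the average over all progressions in $U$.

\begin{definition}
A non-negative function on $U$ is \emph{$r$-flat} if its average on every affine subspace of codimension at most $r$ is at most $1$.
\end{definition}

For a subspace $W$ of frequencies, let $\E_Wf=\sum_{\zeta\in W}\widehat f(\zeta)\chi_\zeta$. This is the average of $f$ over cosets of $W^\perp$. So if $f$ is $r$-flat and $\dim W\leq r$, then $0\leq\E_Wf\leq1$, and
\begin{equation}\label{eq:bessel}
\sum_{\zeta\in W}|\widehat f(\zeta)|^2\leq1.
\end{equation}
In particular, if $r\geq\eps^{-2}+1$, then at most $\eps^{-2}$ frequencies satisfy $|\widehat f(\zeta)|\geq\eps$.

The point of the next lemma is that the threshold $\eps$ does not depend on $B$. The proof decomposes one function into spread pieces, in the spirit of~\cite{AFKLM}.

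\begin{lemma}\label{lem:sparse}
Let $B\geq e$, $0<\eps\leq c$ and $r\geq(\log B/\eps)^C$. Let $f,g,h\colon U\to[0,B]$ be $r$-flat, and let $\mathcal S$ be a set of at most $r/2$ frequencies. Then
\[
\Big|\Lambda(f,g,h)-\sum_{\zeta\in\mathcal S}\widehat f(\zeta)\widehat g(-2\zeta)\widehat h(\zeta)\Big|\leq C\eps+1\big[\exists\zeta\notin\mathcal S:\ |\widehat f(\zeta)|,|\widehat h(\zeta)|\geq\eps\big].
\]
\end{lemma}
\begin{proof}
Let $q$ be the least even integer that is at least $\log(B/\eps)$, and let $q'$ be the dual exponent. For real functions $a,b,b'$, placed in any order, we have the decoupling inequality of~\cite{KM}:
\begin{equation}\label{eq:decouple}
|\Lambda(a,b,b')|\leq\norm a_{q'}\norm{b\star b}_q^{1/2}\norm{b'\star b'}_q^{1/2}.
\end{equation}
To see this, apply H\"older's inequality and expand the $q$th power using differences $d_1,\ldots,d_q$. Adding a common uniform shift to them makes the base points of $b$ and $b'$ independent. Then apply Cauchy--Schwarz over $d_1,\ldots,d_q$.

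Take $r_0=(\log B/\eps)^C$ large enough for the two uses of Theorem~\ref{thm:km} below. If $b$ is $r_0$-flat with values in $[0,B]$, then
\begin{equation}\label{eq:flat}
\norm b_{q'}\leq B^{1/q}\leq e,\qquad\norm{b\star b}_q\leq C.
\end{equation}
The second bound follows by applying Theorem~\ref{thm:km} to $(b+C')/\E[b+C']$, for a large constant $C'$.

\paragraph{Decomposing $g$.} Start with $g'=g$. While $\E g'>\eps$, repeated density increments give an affine subspace $U_j$ with the following properties. Its codimension is at most $r_1=r_0\lceil2\eps^{-2}\log(B/\eps)\rceil$. The average of $g'$ on it is at least $\eps$. No affine subspace of codimension at most $r_0$ in $U_j$ raises this average by a factor greater than $1+\eps^2$. Put $g_j=g'1_{U_j}$, subtract it from $g'$, and repeat. The support of $g'$ shrinks, so the process ends with $g=g'+\sum_jg_j$ and $\E g'\leq\eps$.

Let $m_j=\E g_j$, so that $\sum_jm_j\leq1$. Let $u_j$ be the multiple of $1_{U_j}$ with mean $1$. We claim that for every $r$-flat $h'\colon U\to[0,B]$,
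\begin{equation}\label{eq:replace}
\Lambda(f,g,h')=\sum_jm_j\Lambda(f,u_j,h')+O(\eps).
\end{equation}
Indeed, $\norm{g'}_{q'}\leq\eps(B/\eps)^{1/q}\leq e\eps$, so $g'$ contributes $O(\eps)$ by~\eqref{eq:decouple} and~\eqref{eq:flat}. Next, $\Lambda(f,g_j/m_j-u_j,h')$ is an average of progression counts on triples of translates of $U_j$, the middle one being $U_j$ itself. The restrictions of $f$ and $h'$ to these translates are $r_0$-flat. The middle function is $b-1$, where $b$ is $g_j|_{U_j}$ normalized to have mean $1$. By Theorem~\ref{thm:km}, $\norm{(b-1)\star(b-1)}_q=\norm{b\star b-1}_q\leq C\eps^2$. So each of these counts is $O(\eps)$, which proves~\eqref{eq:replace}.

\paragraph{Projecting $h$.} Start with $W={\sf span}(\mathcal S)$. While some $W'$ of dimension at most $r_1$ satisfies $\norm{\E_{W'}(h-\E_Wh)}_2>\eps$, replace $W$ by $W+W'$. As $r/2\geq r_1(\eps^{-2}+1)$, inequality~\eqref{eq:bessel} shows that this stops within $\eps^{-2}$ steps, with $\dim W\leq r$.

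The Fourier transform of $u_j$ is $1$-bounded and is supported on a subspace of dimension at most $r_1$. By Cauchy--Schwarz and~\eqref{eq:bessel}, $|\Lambda(f,u_j,h-\E_Wh)|\leq\eps$. Applying~\eqref{eq:replace} to $h$ and to $\E_Wh$ gives
\[
\Lambda(f,g,h)=\Lambda(f,g,\E_Wh)+O(\eps)=\sum_{\zeta\in W}\widehat f(\zeta)\widehat g(-2\zeta)\widehat h(\zeta)+O(\eps).
\]
By~\eqref{eq:bessel}, the terms with $\zeta\notin\mathcal S$ contribute at most $1$. They contribute at most $2\eps$ if each of them has $|\widehat f(\zeta)|<\eps$ or $|\widehat h(\zeta)|<\eps$.
\end{proof}

\section{Proof of the Existence Theorem}

\subsection{Counting for Flat, Regular Functions}

Let $V\subseteq\F^m$ be a subspace, and put $W=V^\perp$ and $V_H=V\cap\F^H$. A function $f$ on $V$ has Fourier coefficients $\widehat f(\xi)=\E_{x\in V}f(x)\overline{\chi_\xi(x)}$, indexed by $\xi\in\F^m/W$. For a subspace $W'\supseteq W$, let $|\xi|_{W'}$ be the least weight of a vector in $\xi+W'$, and define the energy
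\[
\mathcal E_{W'}(f)=\sum_{\xi\in\F^m/W}2^{-|\xi|_{W'}}|\widehat f(\xi)|^2.
\]

\begin{proposition}\label{prop:local}
There are $k_0$ and $C_2$, depending only on $p$, such that the following holds. Let $k\geq k_0$, let $D$ be an integer with $\log k\leq D\leq k$, let $K=\dim W$, and set
\[
\eta=k^{-3},\qquad r=\lceil e^{C_2D}\rceil,\qquad\tau=1/r,\qquad\Delta=(K+r)^4.
\]
Suppose that $f\colon V\to[0,e^k]$, and that:
\begin{enumerate}
\item[(a)] Whenever $|H|\geq\eta m/2$, the restriction of $f$ to each coset of $V_H$ in $V$ is $r$-flat.
\item[(b)] $m\geq\Delta$, and every non-zero vector of $W$ has weight at least $\Delta$.
\item[(c)] $\mathcal E_{W+{\sf span}(\xi)}(f)\leq\mathcal E_W(f)+\tau$ for all $\xi\in\F^m$.
\end{enumerate}
Then, extending $f$ by zero to $\F^m$, we have $p^{2K}\Lambda_\mu(f)\geq(\E_{x\in V}f(x))^C-Ce^{-cD}$.
\end{proposition}
\begin{proof}
For $s\in[0,1/2]$, let $w_s=(1-s)\mu+su$ and $\Psi(s)=p^{2K}\Lambda_{w_s}(f)$.

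Call $H\subseteq[m]$ \emph{good} if no non-zero vector of $W$ vanishes on $H$. In that case the projection $V\to\F^{\bar H}$ is onto. Fix a linear right inverse $\iota$ of it, and define $f_x(v)=f(\iota x+v)$ for $x\in\F^{\bar H}$ and $v\in V_H$. Since $V_H$ has codimension $K$ in $\F^H$,
\begin{equation}\label{eq:fibers}
p^{2K}\Lambda_{u^H\times w^{\bar H}}(f)=\E_{x,\ d\sim w^{\bar H}}\,\Lambda(f_x,f_{x+d},f_{x+2d}).
\end{equation}
For $\sigma\leq s$ we have $w_s=\sigma u+(1-\sigma)w_{s'}$, where $s'=(s-\sigma)/(1-\sigma)$. Hence
\begin{equation}\label{eq:mix}
\Psi(s)=\E_{H\subseteq_\sigma[m]}\ p^{2K}\Lambda_{u^H\times w_{s'}^{\bar H}}(f).
\end{equation}
We use this with $\sigma=\eta$ and with $\sigma=\eta':=(K+r)^{-5/2}<\eta$. By (b), the probability that $H$ is not good, or that $|H|<\sigma m/2$, is at most $p^Ke^{-\sigma\Delta}+e^{-\sigma\Delta/8}$. Each term in~\eqref{eq:mix} is at most $p^{2K}e^{3k}$, and $\sigma\Delta\geq(K+r)^{3/2}$. So conditioning on $H$ being good and of size at least $\sigma m/2$ changes~\eqref{eq:mix} by at most $e^{-r}$. From now on $H$ is always conditioned in this way.

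\paragraph{Step 1: consequences of regularity.} Fix a good $H$ with $|H|\geq\eta m/2$. For a character $\zeta$ of $V_H$, define $g_\zeta(x)=\widehat{f_x}(\zeta)$ on $\F^{\bar H}$. By (a), $g_\zeta$ is $1$-bounded and $g_0$ takes values in $[0,1]$. The mean of $g_0$ is the mean of $f$ on $V$. Choose $\xi_\zeta\in\F^m$ that induces $\zeta$ on $V_H$ and vanishes on the image of $\iota$, with $\xi_0=0$. Then $\widehat{g_\zeta}(\beta)=\widehat f(\xi_\zeta+\beta)$ for $\beta\in\F^{\bar H}$. As $H$ is good, distinct vectors of $\F^{\bar H}$ are distinct modulo $W$. We claim that
\begin{equation}\label{eq:reg}
g_0\text{ is }(D,2^{3D}\tau)\text{-regular},\qquad\norm{g_\zeta}_*^2\leq2^{-D}+2^{3D}\tau\quad\text{for }\zeta\neq0.
\end{equation}

First, fix $i$ and consider the vectors $\xi$ with $|\xi|\leq3D$ and $\xi_i\neq0$. As $\Delta>6D$, they are distinct modulo $W$ and satisfy $|\xi|_W=|\xi|$. Adding the $i$th unit vector to $W$ lowers this weight. So by (c), their total Fourier mass is at most $2^{3D}\tau$. This gives the bound on the influences in~\eqref{eq:reg}.

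Next, consider $\mathcal B(\xi)=\{\xi+\beta:\beta\in\F^{\bar H},\ |\beta|\leq D\}$. If $|\xi|_W>2D$, its elements have weight at least $D+1$ modulo $W$, and at most $D$ modulo $W+{\sf span}(\xi)$. So by (c), its mass is at most $2^{D+1}\tau$. If $|\xi|\leq2D$ and $\xi_i\neq0$ for some $i\in H$, then the previous paragraph applies to $\mathcal B(\xi)$. Thus $\mathcal B(\xi)$ has mass at most $2^{3D}\tau$, unless $\xi$ is congruent modulo $W$ to a vector of $\F^{\bar H}$ of weight at most $2D$.

This exception does not occur for $\xi\in\xi_\zeta+\F^{\bar H}$ with $\zeta\neq0$, because such a $\xi$ is non-trivial on $V_H$. It also does not occur for $\xi\in\F^{\bar H}$ with $|\xi|>2D$. Together with~\eqref{eq:ball}, this proves~\eqref{eq:reg}.

\paragraph{Step 2: only the trivial character matters.} Let $w$ be admissible, and let $\eps=e^{-c_1D}$ for a small constant $c_1$. Put $b_\zeta=\Pr_x[|g_\zeta(x)|\geq\eps]$. By the remark after~\eqref{eq:bessel}, $\sum_\zeta b_\zeta\leq\eps^{-2}$. Take $\theta$ small enough for both Fact~\ref{fact:hyp} (with $\kappa=1/12$) and Lemma~\ref{lem:inverse}. Let $\mathcal S=\{0\}\cup\{\zeta:b_\zeta^\theta\geq\eps^3\}$, so that $|\mathcal S|\leq1+\eps^{-2-3/\theta}$. By Fact~\ref{fact:hyp},
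\[
\Pr_{x,d}\big[\exists\zeta\notin\mathcal S:\ |g_\zeta(x)|,|g_\zeta(x+2d)|\geq\eps\big]\leq\sum_{\zeta\notin\mathcal S}b_\zeta^{1+\theta}\leq\eps.
\]
Since $D\geq\log k$ and $C_2$ is large, Lemma~\ref{lem:sparse} applies with $B=e^k$. It shows that~\eqref{eq:fibers} equals
\[
\sum_{\zeta\in\mathcal S}\Lambda_w(g_\zeta,g_{-2\zeta},g_\zeta)+O(\eps).
\]
By~\eqref{eq:reg} and Lemma~\ref{lem:inverse}, the terms with $\zeta\neq0$ contribute $O(|\mathcal S|2^{-\theta D/2})$. This is $O(\eps)$ if $c_1$ is small. Let $F_H$ be the model of $g_0$ given by Lemma~\ref{lem:model}. Then~\eqref{eq:fibers} equals $\Gamma_{\Sigma_w}(F_H)+O(e^{-cD})$.

\paragraph{Step 3: extrapolating to $s=0$.} For $s\in[0,1/2]$, define
\[
G(s)=\E_{H\subseteq_\eta[m]}\ \Gamma_{\Sigma((1-s)/(1-\eta))}(F_H).
\]
As $k$ is large, $1/(1-\eta)\leq t_1$. So $G$ is $C$-tame by Lemma~\ref{lem:gtame}, and Theorem~\ref{thm:cdp} gives
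\[
G(0)\geq(\E_{x\in V}f(x))^C-Ce^{-cD}.
\]
By Step 2 and~\eqref{eq:mix} with $\sigma=\eta$, we have $|\Psi-G|\leq Ce^{-cD}$ on $[\eta,1/2]$.

Now use~\eqref{eq:mix} with $\sigma=\eta'$, and fix the progression in $V_H$ on the right side of~\eqref{eq:fibers}. What remains is $\Lambda_{w_{s'}}$ applied to three $e^k$-bounded functions on $\F^{\bar H}$. So by Theorem~\ref{thm:tame}, on $[\eta',1/2]$ the function $\Psi$ is within $e^{-r}$ of a $Ce^{3k}$-tame function. Since $\eta=k^{-3}$ and $D\leq k$, Fact~\ref{fact:tame}(1) gives $|\Psi-G|\leq Ce^{-cD}$ on $[\eta',1/2]$.

Finally, by Theorem~\ref{thm:tame}, $\Psi$ is $Cp^{2K}e^{3k}$-tame on all of $[0,1/2]$. Since $\eta'\leq c/(K+k)^2$, a second use of Fact~\ref{fact:tame}(1) gives $|\Psi(0)-G(0)|\leq Ce^{-cD}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:exist}}

By increasing $k$ if necessary, we may assume that $k$ is large and that $A$ has density at least $e^{-k}$. Let $M=\sqrt{k\log k}$ and $\gamma=e^{-M}$. Take $D=\lceil C_3M\rceil$, where $C_3$ is large enough that the bound in Proposition~\ref{prop:local} is at least $e^{-CM}$ for functions of mean at least $\gamma/2$. For large $k$ we have $\log k\leq D\leq k$. Let $\eta,r,\tau$ be as in the proposition, and set
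\[
N=\lceil6/(\gamma\tau)\rceil,\qquad R=r+N,\qquad K^*=(k+1)R,\qquad\Delta^*=(K^*+r)^4.
\]
All four numbers are at most $e^{CM}$. As $(k/M)\log k=M$, we may assume that
\[
n\geq2K^*\Delta^*(4/\eta)^{k/M}.
\]
A \emph{cell} is a set $J\subseteq[n]$ together with a coset in $\F^n$ of a subspace $V\subseteq\F^J$. Its annihilator $W$ and its codimension are taken inside $\F^J$. We identify the coset with $V$ by a translation.

\paragraph{Achieving flatness.} Start with the cell $\F^n$. Suppose that there are $H\subseteq J$ with $|H|\geq\eta|J|/4$, a subspace of codimension at most $R$ in $V_H$, and a coset of it inside the current cell, on which the density of $A$ exceeds $e^M$ times the current density. Then move to this coset, with coordinate set $H$.

There are at most $k/M$ such moves. We reach a cell $(J_0,V_0)$ of codimension at most $kR$, with $|J_0|\geq2K^*\Delta^*$. Let $\Theta$ be $e^M$ times the density of $A$ in this cell, and let $f=1_A/\Theta$ on it. Then $f\leq e^k$, the mean of $f$ is $\gamma$, and $f$ is $R$-flat on the cosets of $(V_0)_H$ whenever $|H|\geq\eta|J_0|/4$.

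\paragraph{Achieving regularity.} Consider subcells $(J,V)$ with $|J|\geq|J_0|/2$, where $V$ is cut out of $(V_0)_J$ by at most $N$ linear equations. On such a subcell $f$ satisfies (a), because $V_H$ has codimension at most $N$ in $(V_0)_H$ for every $H\subseteq J$. In particular, the mean of $f$ is at most $1$.

For $H\subseteq_{1/2}J$, a frequency $\xi$ is trivial on $V_H$ with probability at least $2^{-|\xi|_W}$. So $\mathcal E_W(f)$ is at most the expected squared $2$-norm of the average of $f$ over the cosets of $V_H$. This gives
\[
\mathcal E_W(f)\leq1+e^{2k}\Pr[|H|<|J|/4]\leq2.
\]
Define the potential of the subcell as $\mathcal E_W(f)+(4/\gamma)\E f$, with both terms computed on the subcell. It is at least $4$ initially, and it is at most $2+4/\gamma$.

Suppose that we split a subcell into cosets of $(W')^\perp$, where $W'\supseteq W$. The mean of $f$ is preserved on average. By Parseval, the average energy of the parts is $\mathcal E_{W'}(f)\geq\mathcal E_W(f)$. We perform the following two steps for as long as possible, always moving to a part of largest potential.
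\begin{enumerate}
\item If (c) fails for $\xi$, split using $W'=W+{\sf span}(\xi)$. The potential grows by at least $\tau$.
\item If $W$ has a non-zero vector of weight less than $\Delta^*$, with support $I$, split using $W'=W+\F^I$ and delete $I$ from $J$. The deletion does not affect the energy. So the potential does not decrease, and the codimension drops by at least $1$.
\end{enumerate}
As long as the first step has occurred at most $N$ times, the second has occurred at most $kR+N\leq K^*$ times. Hence $|J|\geq|J_0|/2$, and the upper bound on the potential holds. That bound shows that the first step occurs fewer than $N$ times. So the process ends at a subcell that satisfies (a), (b) and (c), and has codimension at most $K^*$. Its potential is at least $4$, so the mean of $f$ on it is at least $\gamma/2$.

\paragraph{Finding the progression.} Pick $x$ uniformly in the coset of $\F^J$ that contains the final cell, and pick $d\sim\mu^J$. By Proposition~\ref{prop:local},
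\[
\Pr[x,x+d,x+2d\in A]\geq p^{-2K^*}e^{-3k}e^{-CM}>3(2/3)^{|J|},
\]
since $|J|\geq\Delta^*$. The right side bounds the probability that $d_J$ misses one of the values $0,1,2$. This proves the first assertion of the theorem. For the second, a set with no somewhat restricted $3$-AP must satisfy $k\log k\geq c\log^2n$. \qed

\section{Proof of the Counting Lemma}

\subsection{Correcting the Frequencies}

\begin{proposition}\label{prop:change}
Let $w$ be a distribution on $\{0,1,2\}$ whose three atoms all have probability at least $\sigma>0$, and let $f\colon\F^n\to[0,1]$. If $\Lambda_w(f)\geq e^{-L}$ with $L\geq1$, then $\Lambda_\mu(f)\geq\exp(-\sigma^{-C}L^2)$.
\end{proposition}
\begin{proof}
Note that $\sigma\leq1/3$. Let $w'=(w-\sigma\mu)/(1-\sigma)$ and $w_s=(1-s)w'+s\mu$, so that $w=w_\sigma$. For $t\leq1$ and $s\in[t/4,t]$ we have $w_s=(1-t)w'+tw_{s/t}$, and $w_{s/t}$ is admissible. Condition on the set of coordinates that use $w'$, and on the values of $x$ and $d$ there. Theorem~\ref{thm:tame} then shows that $s\mapsto\Lambda_{w_s}(f)$ is $C$-tame on $[t/4,t]$.

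By Fact~\ref{fact:tame}(2), if this function reaches $e^{-L'}$ on $[t/4,t]$, where $L'\geq1$, then it reaches $e^{-CL'}$ on $[t/2,t]$. Start from a power of two $t$ with $\sigma\in[t/4,t]$, and double $t$ until it equals $1$. This takes $O(\log(1/\sigma))$ steps. We obtain an admissible distribution $v$ on $\{0,1,2\}$ with $\Lambda_v(f)\geq e^{-L_1}$, where $L_1=\sigma^{-C}L$.

By Lemma~\ref{lem:junta}, there is a set $O$ with $|O|\leq e^{CL_1}$ and $\Lambda_{v^O\times\mu^{\bar O}}(f)\geq e^{-CL_1}$. Let $v_s=(1-s)\mu+sv$. By Theorem~\ref{thm:tame}, the function $s\mapsto\Lambda_{v_s^O\times\mu^{\bar O}}(f)$ is $C$-tame on $[0,1]$. By Fact~\ref{fact:tame}(2), it is at least $e^{-CL_1^2}$ at some $s\leq1/(|O|+1)$. For this $s$ we have the pointwise bound $v_s^O\leq(1+2s)^{|O|}\mu^O\leq e^2\mu^O$. As $f\geq0$, it follows that $\Lambda_\mu(f)\geq e^{-2-CL_1^2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

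Choose an integer $m$ with $k\leq m\leq\exp(C\sqrt{k\log k})$ such that Theorem~\ref{thm:exist} applies to sets of density $\alpha/2$ in $\F^m$. Pick $x\in\F^n$ and a map $\pi\colon[n]\to[m]$ uniformly and independently, and let
\[
A'=\{y\in\F^m:x+y\circ\pi\in A\}.
\]
The expected density of $A'$ is at least $\alpha$. So with probability at least $\alpha/2$ its density is at least $\alpha/2$, and then it contains a progression as in Theorem~\ref{thm:exist}. Hence there are a fixed $y\in\F^m$ and a fixed $a\in\{0,1,2\}^m$, in which all three values appear, such that
\[
\Pr[y,y+a,y+2a\in A']\geq\frac\alpha2(3p)^{-m}\geq e^{-Cm}.
\]
Let $w$ be the empirical distribution of the entries of $a$. The vector $a\circ\pi$ has law $w^{\otimes n}$, and $x+y\circ\pi$ is uniform and independent of it. So the probability above is $\Lambda_w(1_A)$. Proposition~\ref{prop:change}, with $\sigma=1/m$, gives $\Lambda_\mu(1_A)\geq\exp(-m^C)$, as required. \qed

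\section{Discussion and Open Problems}\label{sec:discussion}

The natural goal is $\beta=\alpha^{O_p(1)}$, which would imply that sets without somewhat restricted $3$-APs are exponentially small. For $p\geq5$ we cannot even prove a quasi-polynomial bound. The passage from existence to counting loses only polynomially: if Theorem~\ref{thm:exist} held for $n\geq k^C$, then $\beta\geq\exp(-k^{C'})$ would follow for small $\alpha$. The bottleneck is Proposition~\ref{prop:local}. Its error is additive, so a function of mean $e^{-M}$ needs dimension $e^{O(M)}$.

It would also be interesting to have a bound like ours for differences in $\{0,1\}^n$. Our argument uses the third value twice. The proof of Lemma~\ref{lem:inverse} needs a non-zero difference that is represented in two ways. Step 3 of Proposition~\ref{prop:local} and Lemma~\ref{lem:junta} need the covariance matrix $\Sigma_\mu$ to be non-singular.

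\end{document}
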